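\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{ass}{Assumption}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\pP}{\mathbb P}
\newcommand{\pQ}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\sm}{\mathsf m}
\newcommand{\pa}{\psi^{\mathrm{alg}}}
\newcommand{\ALG}{\mathsf{ALG}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{The Computational Threshold of Pseudo-Maximum Likelihood in High-Dimensional Rank One Inference}
\author{Claude}
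\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how large a pseudo-likelihood can be reached efficiently in rank one matrix estimation. We give a Parisi-type formula and a polynomial time algorithm that attains it at every prescribed norm and overlap. Conversely, a stable algorithm can exceed the formula only by an explicit multiple of its squared correlation with the part of the signal that Bayes message passing misses. Hence no stable algorithm exceeds it when message passing is Bayes optimal. For Gaussian data, a theorem of Fu, Jones, Sohn and Wein then shows that no polynomial of degree $o(N)$ exceeds it, at almost every signal strength. As applications, the pseudo-likelihood for $\mathbb Z_2$ synchronization and the dense block model can be nearly maximized in polynomial time at every signal strength, and two statistically equivalent tasks can have efficient approximation ratios arbitrarily close to $0$ and to $1$.
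\end{abstract}
\maketitle

\section{Introduction}

Consider a symmetric $N\times N$ data matrix $Y$ whose entries on and above the diagonal are, given a hidden vector $\theta\in\R^N$, independent with laws
\[
Y_{ij}\sim \pP_Y\big(\cdot\mid \theta_i\theta_j/\sqrt N\big).
\]
A standard way to estimate $\theta$ is to choose a function $g$ and a compact set $\Omega\subset\R$, and to maximize the pseudo-likelihood $\sum_{i\le j}g(Y_{ij},x_ix_j/\sqrt N)$ over $x\in\Omega^N$. Maximum likelihood and constrained least squares are the main examples.

Grant, Jagannath and Ko \cite{GJK} computed the limit of this maximum and characterized the overlap of the maximizer with $\theta$. They showed that both depend on the likelihood and on $g$ only through four information parameters. These results describe the global maximizer of a non-convex function, and the first direction they list for further research is its computation. For the block model the same question is raised in \cite[Section 1.1]{Mon26}.

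Two theories bear on this question. The first concerns estimation in mean square. Bayes approximate message passing (AMP) \cite{MV} can fall short of the posterior mean \cite{LM}, and for Gaussian data low degree polynomials do no better than AMP \cite{MW,Li,FJSW}. The second concerns optimization when nothing is hidden. Incremental algorithms \cite{Sub,Mon19,EMS,Sel} reach an energy given by an extended Parisi formula. Huang and Sellke \cite{HS} introduced the branching overlap gap property to show that Lipschitz algorithms go no further; see also \cite{HSS}.

Maximizing a pseudo-likelihood involves both difficulties, since an algorithm must find the signal and fit the noise using the same matrix. Much less is known here. Gamarnik, Jagannath and Sen \cite{GJS} proved an overlap gap property for sparse submatrix recovery, which obstructs local Markov chains but does not locate a threshold. The closest work is that of Montanari and Zhou \cite{MZ}, who analyze message passing for empirical risk minimization in multi-index models and obtain a predicted threshold from a control problem. We know of no matching lower bound in a setting where both difficulties are present.

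We prove such matching bounds for rank one inference. We define an explicit function $\pa(S,M)$, the computational counterpart of the function $\psi_{\bar\beta}(S,M)$ of \cite{GJK}. A polynomial time algorithm reaches the value $\pa(S,M)$ with squared norm $S$ and overlap $M$. Conversely, if $m$ is the Bayes AMP estimate, then every stable algorithm satisfies, up to vanishing errors,
\begin{equation}\label{eq:intro}
\cL_N(x)\le \pa\big(\|x\|^2,\ip xm\big)+\frac{\beta_2}{2}\ip{x}{\theta-m}^2 .
\end{equation}
Here $\cL_N$ is the normalized pseudo-likelihood and $\beta_2$ is one of the information parameters. Thus a stable algorithm can beat the formula only by learning something about $\theta$ that AMP does not. Any lower bound matching AMP for estimation therefore becomes a sharp lower bound for optimization. See Section~\ref{sec:main}.

The threshold is universal, but it involves a fifth parameter, the Fisher information of the true model. As a result, the equivalence of inference tasks introduced in \cite{GJK} does not preserve computational difficulty. See Section~\ref{sec:equiv}. For binary labels we show that there is no computational gap at all. See Section~\ref{sec:ex}.

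We close with a word on methods. The algorithm runs Bayes message passing and then an incremental phase, following the ideas of \cite{Mon19,EMS,Sel}. The converse uses a tree of correlated instances, as in \cite{HS}, and reads off a control problem from it, as in \cite{HSS}. The new difficulty is that stability does not prevent an algorithm from knowing $\theta$, so the tree alone cannot see the cost of finding the signal. We place the pair $(x,m)$ on the tree and give the energy of $m$ a large weight. This energy is extremal, which forces $m$ to be a known function of one Gaussian field in the limit. Revealing that field at time zero uses up an initial part of the Parisi time interval and yields \eqref{eq:intro}.

\section{Variational Characterization of the Computational Threshold}\label{sec:main}

\subsection{Data model and assumptions}
Let $\pQ$ be a compactly supported law, $\Theta\sim\pQ$, and $\rho=\E\Theta^2>0$. The coordinates of $\theta$ are i.i.d.\ with law $\pQ$. The law $\pP_Y(\cdot\mid w)$ has density $e^{g_0(y,w)}$, and $\pP_0$ is the null law $w=0$. Fix $R$ so that $[-R,R]$ contains $\Omega$ and the support of $\pQ$. We write $\ip xy=\frac1N\sum_ix_iy_i$ and $\|x\|^2=\ip xx$, and use $|\cdot|$ for the Euclidean or Frobenius norm. Set
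\[
\cL_N(x)=\frac1N\sum_{i\le j}\Big[g\Big(Y_{ij},\frac{x_ix_j}{\sqrt N}\Big)-g(Y_{ij},0)\Big],\qquad S_N(x)=\|x\|^2,\qquad M_N(x)=\ip x\theta .
\]
The pseudo-score is $s=\partial_wg(\cdot,0)$ and the true score is $s_*=\partial_wg_0(\cdot,0)$. The information parameters and the Fisher information are
\[
\beta_1=\operatorname{Var}_0(s),\quad \beta_2=\E_0[ss_*],\quad \beta_3=-\E_0[\partial_w^2g(\cdot,0)],\quad \beta_4=\E_0[s],\qquad \beta_*=\E_0[s_*^2].
\]
The following is assumed throughout. Part (i) is the regularity condition of \cite{GJK}.

\begin{ass}\label{ass}
(i) Each $f\in\{g_0,g\}$ is $C^3$ in $w$ on a neighbourhood of $0$, the functions $\partial_w^2f(\cdot,0)$ and $\partial_w^3f$ are bounded, and $\E_0|\partial_wf(\cdot,0)|^4<\infty$. (ii) The task is well-scored, that is, $\beta_4=0$. Moreover $\beta_1,\beta_*>0$ and $\beta_2\ge0$.
\end{ass}

\subsection{The message passing fixed point}
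For $r\ge0$ and an independent standard Gaussian $G$, let
\[
\eta_r(z)=\partial_z\log\int e^{zy-\beta_*ry^2/2}\,d\pQ(y),\qquad \Psi(r)=\E\,\eta_r\big(\beta_*r\Theta+\sqrt{\beta_*r}\,G\big)^2 .
\]
Thus $\eta_r$ is a posterior mean, and $\Psi$ is continuous and nondecreasing. We speak of the \emph{spectral case} when $\E\Theta=0$ and $\beta_*\rho^2>1$. Put $q_0=\rho-1/(\beta_*\rho)$ in the spectral case and $q_0=(\E\Theta)^2$ otherwise. Comparison with the best affine estimator gives $\Psi(q_0)\ge q_0$. Hence $q_{t+1}=\Psi(q_t)$ increases to a fixed point $q$. Let
\[
C=\begin{pmatrix}\beta_1&\beta_2\\ \beta_2&\beta_*\end{pmatrix},\qquad \mathbf b=(\beta_2,\beta_*),\qquad (U,Z)=q\Theta\,\mathbf b+(\xi,\xi_*),\qquad \sm=\eta_q(Z),
\]
where $(\xi,\xi_*)\sim\mathcal N(0,qC)$ is independent of $\Theta$. Since $U-(\beta_2/\beta_*)Z$ is independent of $(\Theta,Z)$,
\begin{equation}\label{eq:suff}
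\E[\Theta\mid U,Z]=\sm,\qquad \E\sm^2=\E\Theta\sm=q .
\end{equation}
We write $m\in\R^N$ for the Bayes message passing estimate after slowly diverging numbers of steps. It is constructed in Appendix~\ref{app:mp}, and the empirical law of $(\theta_i,m_i)$ converges to the law of $(\Theta,\sm)$.

\subsection{Stable and low degree algorithms}
An \emph{algorithm} is a sequence of measurable maps $x=x_N(Y,\omega)\in\R^N$, where $\omega$ is an independent seed. It may use $g_0$, $g$, $\Omega$ and $\pQ$. Its output $\hat x$ is a point of $\Omega^N$ nearest to $x$. Fix any sequence $\delta_N\to0$, and say that $x$ is \emph{feasible} when $\|x-\hat x\|\le\delta_N$.

\begin{defn}
Let $Y'$ be obtained from $Y$ by resampling each entry from its law given $\theta$, independently with probability $1-e^{-1/N}$. An algorithm is \emph{stable} if $\|x(Y,\omega)-x(Y',\omega)\|\to0$ in probability. It has \emph{low degree} if its coordinates are polynomials in $Y$ of degree $D=o(N)$ and $\sup_N\E\|x\|^5<\infty$.
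\end{defn}

Low degree algorithms are stable, since the Efron--Stein decomposition given $(\theta,\omega)$ shows that $\E\|x(Y)-x(Y')\|^2\le(2D/N)\E\|x\|^2$. Both classes are standard proxies for efficient computation \cite{GJW,HS2}.

\subsection{Main results}
The function $\pa:\R^2\to[-\infty,\infty)$ is defined in Section~\ref{sec:formula}. It depends only on $(\beta_1,\beta_2,\beta_3,\beta_*)$, $\Omega$ and $\pQ$. Let $\ALG=\max\pa$, and let $\pa_\eps(S,M)$ be the supremum of $\pa$ over the $\eps$-neighbourhood of $(S,M)$. Running times count arithmetic operations, evaluations of fixed functions, and eigenvector computations.

\begin{theo}\label{th:alg}
Suppose that $\pa(S,M)>-\infty$. For every $\eps>0$ there is a polynomial time algorithm whose output $\hat x\in\Omega^N$ satisfies, with probability tending to one,
\[
|S_N(\hat x)-S|\le\eps,\qquad |M_N(\hat x)-M|\le\eps,\qquad \cL_N(\hat x)\ge\pa(S,M)-\eps .
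\]
If $\pQ$ is symmetric, the overlap is understood up to the unidentifiable sign of $\theta$.
\end{theo}

The converse is our central result.

\begin{theo}\label{th:stable}
Let $x$ be a stable algorithm, which may also be given $\theta$ as an input. For every $\eps>0$,
\[
\pP\Big(x\text{ is feasible and }\ \cL_N(\hat x)>\pa_\eps\big(S_N(\hat x),\ip{\hat x}m\big)+\frac{\beta_2}2\ip{\hat x}{\theta-m}^2+\eps\Big)\to0 .
\]
\end{theo}

We now remove the excess term for algorithms that see only the data. The data are \emph{Gaussian} if $\pP_Y(\cdot\mid w)=\mathcal N(\lambda_0w,1)$ for some $\lambda_0>0$; the pseudo-likelihood $g$ remains arbitrary. Message passing is \emph{Bayes optimal} if $N^{-2}\E|\theta\theta^\top-\E[\theta\theta^\top\mid Y]|^2\to\rho^2-q^2$.

\begin{theo}\label{th:threshold}
Suppose that one of the following holds.
\begin{enumerate}
\item[(a)] Message passing is Bayes optimal, and $x$ is a stable algorithm.
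\item[(b)] The data are Gaussian, $\Psi'(q)<1$, and $x$ is a low degree algorithm.
\end{enumerate}
Then for every $\eps>0$,
\[
\pP\Big(x\text{ is feasible and }\ \cL_N(\hat x)>\pa_\eps\big(S_N(\hat x),M_N(\hat x)\big)+\eps\Big)\to0 .
\]
In particular, $x$ reaches $\ALG+\eps$ with vanishing probability, while $\ALG-\eps$ is reached in polynomial time.
\end{theo}

Part (b) uses the estimation bound of \cite{FJSW}, where it is also shown that $\Psi'(q)<1$ for almost every $\lambda_0$. It covers the phase in which message passing is not Bayes optimal.

Since $\pa$ is upper semicontinuous and is finite only on a bounded set, we also obtain the statistical performance of the best efficient optimizers.

\begin{cor}
Under (a) or (b), suppose that $x$ is feasible with probability tending to one and that $\cL_N(\hat x)\to\ALG$ in probability. Then the distance from $(S_N(\hat x),M_N(\hat x))$ to the set of maximizers of $\pa$ tends to zero in probability.
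\end{cor}

\subsection{A variational representation for $\pa$}\label{sec:formula}
If $S<0$ or $M^2>qS$, set $\pa(S,M)=-\infty$. Otherwise put $t_0=M^2/q$, with the convention $M/q=0$ when $q=0$.

A \emph{control} consists of a filtration $(\cF_t)_{t_0\le t\le S}$, an $\cF_{t_0}$-measurable copy of $(U,Z)$, an $(\cF_t)$-Brownian motion $B$ with $B_{t_0}=0$, and an $\Omega$-valued random variable $X$. Write $X_t=\E[X\mid\cF_t]$. The control is \emph{admissible} if
\begin{equation}\label{eq:adm}
\E X^2=S,\qquad \E X\sm=M,\qquad \E X_t^2\ge t\quad\text{for all }t\in[t_0,S].
\end{equation}
We define
\begin{equation}\label{eq:control}
\pa(S,M)=\sup_{\text{admissible}}\E\Big[X\Big(\frac MqU+\sqrt{\beta_1}B_S\Big)\Big]-\frac{\beta_2}2M^2-\frac{\beta_3}4S^2 .
\end{equation}
Martingale problems of this kind, without a signal, appear in \cite{EMS,Mou}.

There is also a Parisi form. For a step function $\gamma\ge0$ and $\mu\in\R$, let $\Phi_{\gamma,\mu}$ be the Cole--Hopf solution of
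\[
\partial_t\Phi+\frac{\beta_1}2\big(\partial_y^2\Phi+\gamma(t)(\partial_y\Phi)^2\big)=0,\qquad \Phi(S,y)=\max_{x\in\Omega}(xy+\mu x^2).
\]

\begin{prop}\label{prop:dual}
The function $\pa$ is upper semicontinuous. For $S\ge0$ and $M^2\le qS$,
\[
\pa(S,M)=\inf_{\gamma,\lambda,\mu}\Big\{\E\Phi_{\gamma,\mu}\Big(t_0,\frac MqU+\lambda\sm\Big)-\frac{\beta_1}2\int_{t_0}^St\gamma(t)\,dt-\lambda M-\mu S\Big\}-\frac{\beta_2}2M^2-\frac{\beta_3}4S^2 .
\]
\end{prop}

This differs from the formula of \cite{GJK} for the true maximum in two ways, one for each source of hardness. First, $\gamma$ need not be monotone, which accounts for overlap gaps. Second, the signal enters only through $(U,Z)$, and time starts at $M^2/q$. An efficient algorithm can correlate with $\theta$ only through $m$, so an overlap $M$ uses up $M^2/q$ of its squared norm.

\section{Statistical and Computational Equivalence of Inference Tasks}\label{sec:equiv}

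Let $\OPT$ be the limit of $\max_{\Omega^N}\cL_N$. In \cite{GJK}, two tasks are called \emph{strongly equivalent} if they share $(\beta_1,\dots,\beta_4)$. Such tasks have the same constrained maxima, and so the same $\OPT$. By Section~\ref{sec:main}, they also have the same $\ALG$ if they share $\beta_*$. This extra condition cannot be dropped.

\begin{theo}\label{th:sep}
For every $\eps>0$ there are two strongly equivalent tasks, with the same Bernoulli prior, the same set $\Omega=\{0,1\}$, the same least squares pseudo-likelihood, and $\OPT>0$, such that the following holds. In the first, every low degree algorithm reaches $\eps\,\OPT$ with vanishing probability. In the second, a polynomial time algorithm reaches $(1-\eps)\OPT$ with probability tending to one.
\end{theo}

\section{Examples: $\mathbb Z_2$ Synchronization and the Block Model}\label{sec:ex}

For binary labels neither source of hardness is present.

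\begin{theo}\label{th:binary}
Let $\Omega=\{-1,1\}$ and let $\pQ$ be any law on $\{-1,1\}$. Then $\ALG=\OPT$. Thus for every $\eps>0$, a polynomial time algorithm finds $\hat x$ with $\cL_N(\hat x)\ge\max_{\Omega^N}\cL_N-\eps$, with probability tending to one.
\end{theo}

This applies, at every signal strength, to $\mathbb Z_2$ synchronization, to the block model with edge probabilities $\frac12\pm\mu_0/\sqrt N$, and to the signs of a spiked Wigner matrix. The likelihood may be misspecified. The proof uses Lopatto's theorem that the Parisi measure of the Sherrington--Kirkpatrick model has connected support \cite{L1,L2}. It does not follow directly from the algorithm of \cite{Sel}, because the effective external field points along the unknown vector $\theta$.

\section{Extensions and Directions for Further Research}

One case is left open. For non-Gaussian data, when message passing is not Bayes optimal, we have Theorems~\ref{th:alg} and~\ref{th:stable} but have not proved that the excess term vanishes. This calls for a version of \cite{FJSW} for such data. We have also not treated ill-scored tasks, or the case $\beta_2<0$, where our Gaussian comparison has the wrong sign. Finally, the exponent in our running time depends on $\eps$. We expect that Onsager corrections reduce it to $O_\eps(N^2)$ operations after initialization.

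\appendix

\section{Outline of Proofs}

Appendix~\ref{app:univ} reduces $\cL_N$ to a quadratic form. Appendix~\ref{app:mp} proves state evolution for an iteration that uses both score matrices, constructs $m$, and proves Theorem~\ref{th:alg}. Appendix~\ref{app:tree} builds a tree of outputs from a stable algorithm. Appendix~\ref{app:upper} turns this tree into an admissible control and proves Theorem~\ref{th:stable}. Appendix~\ref{app:orth} proves Theorem~\ref{th:threshold}, and Appendix~\ref{app:rest} contains the remaining proofs. Throughout, $K$ denotes constants independent of $N$, and limits of random quantities are in probability unless stated otherwise.

\section{Universality}\label{app:univ}

By Assumption~\ref{ass}, the density of $\pP_Y(\cdot\mid w)$ with respect to $\pP_0$ is $\exp(ws_*+O(w^2))$. It integrates to one, so $s_*$ has an exponential moment. The density is therefore $1+ws_*+O(w^2)$ in every $L^p(\pP_0)$, and $\E_0s_*=0$.

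Let $\mathbf A_{ij}=(A_{ij},A^*_{ij})=N^{-1/2}(s(Y_{ij}),s_*(Y_{ij}))$ for $i\ne j$, with zero diagonal, and let $\mathbf W=(W,W^*)=\mathbf A-\E[\mathbf A\mid\theta]$. By H\"older's inequality, conditionally on $\theta$ and uniformly in it,
\begin{equation}\label{eq:mom}
\E\mathbf A_{ij}=\frac{\theta_i\theta_j}N\mathbf b+O(N^{-3/2}),\qquad \operatorname{Cov}(\mathbf W_{ij})=\frac CN+O(N^{-3/2}),\qquad \E|\mathbf W_{ij}|^3\le KN^{-3/2}.
\end{equation}

Put $\|\Xi\|_\square=\max_{x,y\in[-R,R]^N}\ip x{\Xi y}$. Suppose that $\Xi$ is symmetric with independent centred entries of variance at most $\sigma^2/N$. Symmetrization and a union bound over the corners of the cube give $\E\|\Xi\|_\square\le K\sigma$, and the Efron--Stein inequality gives $\operatorname{Var}\|\Xi\|_\square\le K\sigma^2/N$. Let $\mathbf W^L$ be obtained by truncating the scores at level $L$ and recentring. Then, in expectation and with probability tending to one,
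\begin{equation}\label{eq:trunc}
\|\mathbf W-\mathbf W^L\|_\square\le KL^{-1/2},\qquad \|\mathbf W^L\|_{\rm op}\le KL .
\end{equation}

\begin{lem}\label{lem:expand}
Uniformly over $x\in[-R,R]^N$,
\[
\cL_N(x)=\tfrac12\ip x{Wx}+\tfrac{\beta_2}2M_N(x)^2-\tfrac{\beta_3}4S_N(x)^2+o(1).
\]
For fixed $\delta\in(0,1)$, with probability tending to one, $|\cL_N(x)-\cL_N(y)|\le K\delta^{1/3}$ for all $x,y\in[-R,R]^N$ with $\|x-y\|\le\delta$.
\end{lem}

\begin{proof}
Expand $g$ to second order in $w$. The remainder and the diagonal contribute $O(N^{-1/2})$. So do the fluctuations of $\partial_w^2g(Y_{ij},0)$, by the bound on $\|\cdot\|_\square$, and its conditional mean is $-\beta_3+o(1)$. Now use \eqref{eq:mom}. For the second claim take $L=\delta^{-2/3}$ in \eqref{eq:trunc}.
\end{proof}

We also use Lindeberg's principle \cite{CH}. Consider finitely many symmetric matrices $\Xi^\alpha$ whose entry vectors $(\Xi_{ij}^\alpha)_\alpha$ are independent and centred, with covariance $c/N+O(N^{-3/2})$ and third moments $O(N^{-3/2})$. For fixed weights $w_\alpha$ and any set $\Sigma$ of tuples of vectors in $[-R,R]^N$, the quantity $\E\sup_{V\in\Sigma}\sum_\alpha w_\alpha\ip{V^\alpha}{\Xi^\alpha V^\alpha}$ changes by $o(1)$ when the $\Xi^\alpha$ are replaced by jointly Gaussian GOE matrices with covariance $c$. Indeed, pass to a net of size $e^{KN}$ and replace the maximum by $\frac1{bN}\log\sum e^{bN(\cdot)}$, at a cost $K/b$. Each of the $O(N^2)$ swaps then costs $O_b(N^{-5/2})$.

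\section{Message Passing and the Algorithm}\label{app:mp}

\subsection{State evolution}
The entries of $A$ and $A^*$ are dependent and non-Gaussian. We therefore use a self-avoiding iteration, related to the non-backtracking one in \cite{BLM}, whose analysis is short. Let $\omega_i$ be i.i.d.\ uniform on $[0,1]$, and let $F_1,F_2,\dots$ be bounded Lipschitz functions. For sets $I\subset[N]$ of bounded size and $i\notin I$, put
\begin{equation}\label{eq:iter}
h_i^{t+1,I}=\sum_j\mathbf A_{ij}f_j^{t,I\cup i}\in\R^2,\qquad f_i^{t,I}=F_t(\omega_i,h_i^{1,I},\dots,h_i^{t,I})\quad(t\ge1),
\end{equation}
with $f^{t,I}=0$ on $I$ and $f^{0,I}=v^I$. For fixed $t$ this takes polynomial time.

Outside the spectral case, $v^I$ equals $\E\Theta$ off $I$, and we put $F_0=\E\Theta$. In the spectral case, $v^I$ is the top eigenvector of $A^{*I}$, the matrix $A^*$ with the rows and columns in $I$ set to zero. It is normalized by $\|v^I\|^2=q_0$ and $\ip{v^I}\theta\ge0$, and we put $F_0(h)=h_2/(\beta_*\rho)$, as in \cite{MV}. The choice of sign is discussed below.

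Given $\theta$, the vector $f^{t,I}$ is independent of the rows in $I$. By \eqref{eq:mom}, if $y$ is independent of row $i$ given $\theta$, then
\begin{equation}\label{eq:row}
\E\Big|\sum_j\mathbf A_{ij}y_j\Big|^2\le K\E\|y\|^2 .
\end{equation}
A superscript $[e]$ means that the entry $Y_e$ has been resampled.

\begin{lem}\label{lem:init}
The coordinates of $v^I$ have bounded moments of every order. Moreover $\|v^I\|^2\to q_0$, $\ip{v^I}\theta\to q_0$, and $v_i^I-F_0(h_i^{1,I})\to0$ in $L^2$. For every $t\ge0$,
\begin{equation}\label{eq:infl}
\E|f^{t,I}-f^{t,I\cup k}|^2\le K,\qquad \E|f^{t,I}-f^{t,I,[e]}|^2\le K/N .
\end{equation}
\end{lem}

\begin{proof}
For $t=0$ only the spectral case needs proof. We use the standard description of the outlier of a deformed Wigner matrix \cite{BN,KY}. With probability $1-O(N^{-p})$ for every $p$:
\begin{itemize}
\item the top eigenvalue of $A^{*I}$ is $\lambda_*+O(N^{-1/4})$, where $\lambda_*=\beta_*\rho+1/\rho$;
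\item all other eigenvalues have modulus at most $2\sqrt{\beta_*}+o(1)$;
\item the squared cosine between the top eigenvector and $\theta$ is $1-1/(\beta_*\rho^2)+o(1)$.
\end{itemize}
This applies because the entries are subexponential, and the errors in \eqref{eq:mom} and the diagonal change the matrix by $N^{-1/2+o(1)}$ in norm. The third item gives $\ip{v^I}\theta\to q_0$.

On this event the Davis--Kahan inequality gives
\[
|v^I-v^{I\cup k}|\le K|(A^{*I}-A^{*I\cup k})v^{I\cup k}|=K|h^{1,I}_{k,2}| .
\]
The right side has bounded moments, and hence so does $v_k^I$. In the same way, resampling $e=\{k,l\}$ moves $v^I$ by at most $K|A_e^*-A_e^{*[e]}|(|v_k^I|+|v_l^I|)$. This proves \eqref{eq:infl} for $t=0$.

Let $\lambda_1$ be the top eigenvalue and $a$ the $k$th row of $A^{*I}$. Let $w$ be $v^I$ with coordinate $k$ set to zero, and let $\Pi$ project orthogonally to $v^{I\cup k}$. Then $\lambda_1v_k^I=a\cdot w$ and $(\lambda_1-A^{*I\cup k})w=v_k^Ia$. Therefore
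\[
\lambda_1v_k^I=(1+o(1))\,h^{1,I}_{k,2}+v_k^I\;a\cdot(\lambda_1-A^{*I\cup k})^{-1}\Pi a .
\]
After $\lambda_1$ is replaced by $\lambda_*$, the matrix in the last term is independent of $a$ given $\theta$. By the semicircle law the quadratic form tends to $1/\rho$. Hence $\beta_*\rho\,v_k^I-h^{1,I}_{k,2}\to0$.

Finally, \eqref{eq:infl} follows for all $t$ by induction, applying \eqref{eq:row} to each coordinate other than $k$ or the endpoints of $e$. Coordinate $k$ contributes $O(1)$, and the endpoints of $e$ contribute $O(1/N)$.
\end{proof}

The limit of \eqref{eq:iter} is the recursion
\begin{equation}\label{eq:se}
\mathsf h^{t+1}=\E[\Theta\mathsf f^t]\,\Theta\,\mathbf b+\Gamma^t,\qquad \mathsf f^t=F_t(\omega,\mathsf h^1,\dots,\mathsf h^t),\qquad \E\Gamma^r(\Gamma^t)^\top=\E[\mathsf f^r\mathsf f^t]\,C .
\end{equation}
Here $(\Gamma^t)$ is centred Gaussian and independent of $(\Theta,\omega)$. It starts from $\mathsf h^1=q_0\Theta\mathbf b+\Gamma^0$ with $\Gamma^0\sim\mathcal N(0,q_0C)$, and $\mathsf f^0=F_0(\mathsf h^1)$. A direct computation gives $\E\Theta\mathsf f^0=\E(\mathsf f^0)^2=q_0$, so this is consistent.

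\begin{prop}\label{prop:se}
For every $t\ge1$, the empirical law of $(\theta_i,\omega_i,h_i^{1,I},\dots,h_i^{t,I})$ converges to the law of $(\Theta,\omega,\mathsf h^1,\dots,\mathsf h^t)$. The vector $x=f^{t,\emptyset}$ is stable, and $\frac12\ip x{\mathbf Wx}\to\E[\mathsf f^t\Gamma^t]$.
\end{prop}

\begin{proof}
Suppose the first claim holds up to time $t\ge0$ for all $I$. With Lemma~\ref{lem:init}, the inner products among $\theta,f^{0,I},\dots,f^{t,I}$ then converge to their values in \eqref{eq:se}. Fix $i\ne k$. By \eqref{eq:row} and \eqref{eq:infl}, the fields at $i$ and $k$ up to time $t+1$ change by $o(1)$ if we compute them from the vectors $f^{r,I\cup\{i,k\}}$. Given $\theta$ and these vectors, the fields at $i$ and at $k$ are independent, and Lyapunov's central limit theorem applies to each. So two coordinates converge in law to independent copies of \eqref{eq:se}. By exchangeability this proves the claim at time $t+1$.

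By the Efron--Stein decomposition, $\E|x(Y)-x(Y')|^2\le\frac1N\sum_e\E|x-x^{[e]}|^2\le K$. Hence $x$ is stable.

Write $x^j=f^{t,\{j\}}$, $d_{ij}=x_i-x_i^j$ and $u_{ij}=x_i^jx_j^i$. Then
\[
\tfrac12\ip x{Wx}=\frac1N\sum_ix_i\sum_jW_{ij}x_j^i-\frac1N\sum_{i<j}W_{ij}u_{ij}+\frac1N\sum_{i<j}W_{ij}d_{ij}d_{ji}.
\]
The first term tends to $\E[\mathsf f^t\Gamma^t_1]$ by the first claim and \eqref{eq:row}. In the third, $\sum\E d_{ij}^2\le KN$. So entries with $|W_{ij}|\le\eps$ contribute at most $K\eps$ in mean, and by \eqref{eq:mom} the others contribute at most $K\eps^{-2}N^{-1/2}$.

For the second term, let $\Delta_e$ be the identity minus the average over $Y_e$. Since $u_e$ does not involve $Y_e$, for $e\ne e'$ we have $\E[W_eu_eW_{e'}u_{e'}]=\E[(W_e\Delta_{e'}u_e)(W_{e'}\Delta_eu_{e'})]$. By Cauchy--Schwarz and \eqref{eq:infl},
\[
\E\Big(\sum_eW_eu_e\Big)^2\le KN+\frac KN\sum_{e,e'}\E(\Delta_{e'}u_e)^2\le KN .
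\]
So the second term vanishes. The same proof applies to $W^*$.
\end{proof}

\subsection{The estimate $m$}
The \emph{Bayes iteration} takes $F_{t+1}=\eta_{q_t}(h^{t+1}_2)$. For this choice,
\begin{equation}\label{eq:nested}
\E\mathsf f^r\mathsf f^t=\E\Theta\mathsf f^r=q_r\qquad(r\le t).
\end{equation}
Indeed, suppose this holds up to $t$. Then the $\mathsf h_2^{r+1}$, $r\le t$, are the values at times $\beta_*q_r$ of a Brownian motion with drift $\Theta$. So $\mathsf f^{t+1}=\E[\Theta\mid\mathsf h_2^1,\dots,\mathsf h_2^{t+1}]$, and \eqref{eq:nested} follows for $t+1$.

In particular $\E(\mathsf f^{t+1}-\mathsf f^t)^2=q_{t+1}-q_t\to0$. We set $m=f^{t_N,\emptyset}$, where $t_N\to\infty$ sufficiently slowly. Proposition~\ref{prop:se} gives the following.

\begin{lem}\label{lem:m}
The vector $m$ is stable, the empirical law of $(\theta_i,m_i)$ converges to the law of $(\Theta,\sm)$, and $\frac12\ip m{W^*m}\to e_*:=\E[\sm\xi_*]$.
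\end{lem}

The signs in the spectral case can be chosen without $\theta$. The moment bounds above give $\max_{|I|\le t}\|v^I-v^\emptyset\|\to0$, so we align each $v^I$ with $v^\emptyset$. If $\pQ$ is not symmetric, then $\E\sin(a\mathsf f^0)\ne0$ for some $a$, and $\frac1N\sum_i\sin(av^\emptyset_i)$ identifies the remaining sign. If $\pQ$ is symmetric, the other sign amounts to replacing $\theta$ by $-\theta$. This preserves the law of $(\theta,Y)$ and replaces $m$ by $-m$.

\subsection{Proof of Theorem~\ref{th:alg}}
\emph{Step 1: discretization.} Take a nearly optimal admissible control. Let $t_k=t_0+k\Delta$ with $\Delta=(S-t_0)/n$ and $n$ large; if $t_0=S$ take $n=0$. Put $b_k=(B_{t_k}-B_{t_{k-1}})/\sqrt\Delta$.

We realize the joint law of $(U,Z,X_{t_0},b_1,X_{t_1},\dots,b_n,X_{t_n})$ by sampling each $X_{t_k}$ from its conditional law, using the seed $\omega$. Thus we may work with independent $(\Theta,U,Z),\omega,b_1,\dots,b_n$, and with
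\[
X_{t_k}\in\mathcal V_k:=L^2(\omega,U,Z,b_1,\dots,b_k).
\]
Call this the ideal law. By \eqref{eq:adm}, $X=X_{t_n}$, and the projection of $X$ on $\mathcal V_k$ has squared norm at least $t_k$. By \eqref{eq:suff}, $\E\Theta F=\E\sm F$ for all $F\in\mathcal V_n$.

\emph{Step 2: the queries.} We choose orthonormal $u_k\in\mathcal V_{k-1}$, all orthogonal to $\sm$, with $\E Xu_1=0$ and $\E Xu_k=\sqrt\Delta$ for $2\le k\le n$. This is possible. The orthogonal complement of $\sm,u_1,\dots,u_{k-1}$ in $\mathcal V_{k-1}$ is infinite dimensional, and for $k\ge2$ the projection of $X$ on it has squared norm at least $t_{k-1}-t_0-(k-2)\Delta=\Delta$.

Approximate the $u_k$ by bounded Lipschitz functions of the same variables, and restore the orthogonality relations by Gram--Schmidt. Approximate $X$ by a Lipschitz function $F$ with values in $[-R,R]$.

\emph{Step 3: the iteration.} Run $T$ Bayes steps. Then take $F_{T+k}=u_k$ for $1\le k\le n$ and $F_{T+n+1}=F$, substituting $h^{T+1}$ for $(U,Z)$ and $h_1^{T+k+1}/\sqrt{\beta_1}$ for $b_k$. Let $x$ be the last iterate.

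As $T\to\infty$, the law of these variables under \eqref{eq:se} tends to the ideal law. This follows by induction on $k$. We have $\mathsf f^T-\eta_q(\mathsf h^{T+1}_2)\to0$ in $L^2$. So the mean and the covariances of the $k$th new field are given in the limit by $\E\Theta u_k=\E\sm u_k=0$ and $\E u_ju_k=\delta_{jk}$.

In the same limit, the regression of $\Gamma_1^{T+n+1}$ on $(\xi,\xi_*,b_1,\dots,b_n)$ is $\frac{\E F\sm}q\xi+\sqrt{\beta_1}\sum_k\E[Fu_k]b_k$. The residual is independent of $F$. By Proposition~\ref{prop:se}, $\frac12\ip x{Wx}$ is therefore arbitrarily close to
\[
\frac{\E F\sm}q\,\E F\xi+\sqrt{\beta_1}\sum_k\E[Fu_k]\,\E[Fb_k].
\]
Up to the errors of Step 2 and an error $O(\sqrt\Delta)$ from $k=1$, this equals
\[
\E\Big[X\Big(\frac Mq\xi+\sqrt{\beta_1}B_S\Big)\Big]=\E\Big[X\Big(\frac MqU+\sqrt{\beta_1}B_S\Big)\Big]-\beta_2M^2 .
\]
Also $S_N(x)$, $M_N(x)$ and $\|x-\hat x\|$ are arbitrarily close to $S$, $M$ and $0$. Lemma~\ref{lem:expand} completes the proof. \qed

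\section{Trees of Correlated Instances}\label{app:tree}

The argument of \cite{HS} assumes that the overlaps of the algorithm concentrate, which stability does not imply. For our purposes it is enough that a tree of outputs appears with probability $e^{-o(N)}$. The idea of working with such small probabilities, and bounding them below by Cauchy--Schwarz, is from \cite{HS2}.

Let $P$ be a Markov kernel on a standard Borel space, reversible for a law $\mu$. Let $\pP_n$ be the law of $(Y,Y')$ with $Y\sim\mu$ and $Y'\sim P^n(Y,\cdot)$. For leaves $u,v$ of a rooted tree, $u\wedge v$ is the depth of their last common ancestor.

\begin{lem}\label{lem:tree}
For $\delta,\eps,p\in(0,1)$ and $k\ge2$ there is $K=K(\delta,\eps,p,k)$ with the following property. Let $y$ map an event $E$ into the unit ball of $\R^{N\times2}$, and suppose that
\[
\pP_1\big(Y,Y'\in E,\ |y(Y)-y(Y')|^2\le\delta\big)\ge p .
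\]
Then for every integer $J\ge0$ there are $\ell\le9/\delta$, integers $2^J=n_1\ge\dots\ge n_\ell\ge1$, and $2\times2$ matrices $0\preceq Q_0\preceq\dots\preceq Q_\ell$ with $\tr(Q_j-Q_{j-1})\le3\delta$, such that the following holds. Run the Markov chain on the $k$-ary tree of depth $\ell$, with law $\mu$ at the root and kernel $P^{n_j}$ into depth $j$. With probability at least $\exp(-K2^J)$, all leaves $u,v$ satisfy
\[
Y^u\in E,\qquad |y(Y^u)^\top y(Y^v)-Q_{u\wedge v}|\le\eps .
\]
\end{lem}

\begin{proof}
Fix a small $\eta\le\delta^2/100$ and a large $\kappa$. A \emph{state} is a tuple $(E,y,Q,n,r,c)$ with two properties. First, $Q\succeq0$ has trace at most one, and on $E$ the matrix $y^\top y$ is within $\eta$ of $Q$ in trace norm. Second, for some measurable function $a$,
\[
\pP_n\big(Y'\in E,\ |y(Y')-a(Y)|^2\le r\big)\ge e^{-c}.
\]
After shrinking $E$ by pigeonhole, the hypothesis gives a state with $n=1$, $r=\delta$ and $c\le K$.

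\emph{Centring a state.} Let $\pi(Y)$ be the probability of the displayed event given $Y$, and let $\nu_Y$ be the law of $Y'$ given $Y$ and this event. Choose measurably a maximizer $z(Y)$ of $z\mapsto\int e^{-\kappa|y-z|^2}d\nu_Y$. The maximum is at least $e^{-\kappa r}$. So the tilted law $\tilde\nu_Y\propto e^{-\kappa|y-z(Y)|^2}\nu_Y$ satisfies $\tilde\nu_Y\le e^{\kappa r}\nu_Y$. Under $\tilde\nu_Y$,
\begin{equation}\label{eq:centre}
\E y=z(Y),\qquad \operatorname{Cov}(y)\preceq I/(2\kappa),\qquad \E|y-z(Y)|^2\le r .
\end{equation}
The first two are the optimality conditions. The third says that the relative entropy of $\tilde\nu_Y$ with respect to $\nu_Y$ is nonnegative.

By pigeonhole there are a set $E^+\subset\{\pi\ge e^{-c}/2\}$ with $\int_{E^+}\pi\,d\mu\ge e^{-c-K}$, and a matrix $Q^+\succeq0$ of trace at most one, such that $z^\top z$ is within $\eta$ of $Q^+$ on $E^+$. Let $d=\tr(Q-Q^+)$. By \eqref{eq:centre}, $Q-Q^+\succeq-2\eta I$, and on $E^+$ the variance $\E|y-z(Y)|^2$ is within $2\eta$ of $d$. In particular $d\le r+2\eta$. Markov's inequality gives $\tilde\nu_Y(|y-z(Y)|^2\le d+3\eta)\ge\eta/2$. Hence, as long as $r\le2\delta$,
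\begin{equation}\label{eq:step}
\pP_n\big(Y\in E^+,\ Y'\in E,\ |y(Y')-z(Y)|^2\le d+3\eta\big)\ge e^{-c-K}.
\end{equation}

\emph{The recursion.} We centre the current state and then do one of three things.
\begin{enumerate}
\item If $n=2^J$, record the level $(E^+,z,Q^+,\tilde\nu,n)$ and stop.
\item If $n<2^J$ and $d+3\eta\le\delta/4$, take two copies of $Y'$, independent given $Y$. Their joint law is $\pP_{2n}$. By \eqref{eq:step} and Cauchy--Schwarz, $(E,y,Q,2n,\delta,2c+2K)$ is a state, with $a=y$. Continue from it.
\item Otherwise record the level $(E^+,z,Q^+,\tilde\nu,n)$. By \eqref{eq:step} and the symmetry of $\pP_n$, the tuple $(E^+,z,Q^+,n,d+3\eta,c+K)$ is a state, with $a=y$. Continue from it.
\end{enumerate}
Case (3) lowers $\tr Q$ by at least $\delta/8$, so it occurs at most $8/\delta$ times. It raises $r$ by at most $5\eta$, so $r$ and $d$ never exceed $2\delta$. The ratio $(c+2K)/n$ is unchanged in case (2) and grows by at most $K$ in case (3). Thus the recursion stops, and $c=O(2^J)$ throughout.

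\emph{The tree.} Assign the recorded levels to depths $\ell-1,\dots,0$, and the initial state to depth $\ell$. Sample the root from $\mu$ conditioned on the last set $E^+$, and sample children using the kernels $\tilde\nu$. This law has density at most $\exp(K2^J)$ with respect to the chain in the statement, and all its leaves lie in $E$.

Label each vertex by the function of its level. By \eqref{eq:centre}, the labels form a martingale along each ray, with increments of conditional covariance at most $I/(2\kappa)$. For distinct leaves $u,v$ with last common ancestor $w$,
\[
y_u^\top y_v-y_w^\top y_w=(y_u-y_w)^\top y_v+y_w^\top(y_v-y_w),
\]
so each entry has second moment at most $2\ell/\kappa$. For large $\kappa$, all these matrices have norm at most $\eps/2$ with probability at least $1/2$. Finally add $2j\eta I$ to $Q_j$, to make the sequence increasing, and take $\eta$ small.
\end{proof}

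\section{The Upper Bound for Stable Algorithms}\label{app:upper}

We first record that the energy $e_*$ of Lemma~\ref{lem:m} is extremal.

\begin{lem}\label{lem:rigid}
Let $\sm'$ be defined on the same space as $(\Theta,\xi_*)$, and suppose that $(\Theta,\sm')$ has the law of $(\Theta,\sm)$. Then $\E\sm'\xi_*\le e_*$, with equality only if $\sm'=\sm$ almost surely.
\end{lem}

\begin{proof}
We have $\eta_q=\phi'$ for a convex function $\phi$, with Legendre transform $\phi^*$. By the Fenchel--Young inequality, $\E\sm'Z\le\E\phi^*(\sm')+\E\phi(Z)=\E\sm Z$, with equality only if $\sm'=\phi'(Z)$. Subtract $\beta_*q\,\E\sm'\Theta=\beta_*q\,\E\sm\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:stable}]
Clip the coordinates of $x$ to $[-R,R]$. This preserves stability and does not increase $\|x-\hat x\|$. Let $V=(x,m)$, let $\varpi_N$ be the empirical law of $(\theta_i,x_i,m_i)$, and let $e_N=\frac12\ip x{Wx}$.

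Suppose that the event in the theorem has probability bounded below along a subsequence. Conditionally on it, $(\varpi_N,e_N)$ is tight. Pass to a further subsequence along which it converges in law, and take a point $(\varpi,e)$ in the support of the limit. Every neighbourhood of this point has probability bounded below.

Let $(\Theta,X,\sm')\sim\varpi$. Then $X\in\Omega$, and $(\Theta,\sm')$ has the law of $(\Theta,\sm)$. Put
\[
S=\E X^2,\qquad M=\E X\sm',\qquad M'=\E X\Theta,\qquad Q=\begin{pmatrix}S&M\\M&q\end{pmatrix}.
\]
By Lemma~\ref{lem:expand}, we reach a contradiction once we show that
\begin{equation}\label{eq:goal}
e+\tfrac{\beta_2}2M'^2-\tfrac{\beta_3}4S^2\le\pa(S,M)+\tfrac{\beta_2}2(M'-M)^2 .
\end{equation}
Fix $\Lambda>0$, $\delta\in(0,1)$ and $k\ge2$. From now on $\eps$ is a new small parameter.

\emph{Step 1: a tree of good configurations.} Let $E$ be the event that $\varpi_N$ is within Wasserstein distance $\eps$ of $\varpi$ and
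\[
\tfrac12\ip x{W^Lx}+\tfrac\Lambda2\ip m{W^{*L}m}\ge e+\Lambda e_*-\eps .
\]
For large fixed $L\ge\eps^{-2}$, its probability is bounded below, by \eqref{eq:trunc} and Lemma~\ref{lem:m}.

Since $V$ is stable, the triangle inequality gives a sequence $a_N\to\infty$, $a_N\le N$, such that $\|V(Y)-V(Y')\|\to0$ when entries are resampled with probability $1-e^{-a_N/N}$. Let $P$ be this resampling kernel. It is reversible and positive semidefinite, so $\pP(Y,Y'\in E)\ge\pP(E)^2$. We can therefore fix $(\theta,\omega)$ for each $N$ so that the hypothesis of Lemma~\ref{lem:tree} holds for a rescaling of $V$, with $p$ independent of $N$.

Apply the lemma with $2^J\asymp N/\sqrt{a_N}$, adjusting its parameters for the rescaling. Let $\Sigma$ be the set of tuples $(V^u)$ in $[-R,R]^{N\times2}$, indexed by the leaves, such that each $(\theta,V^u)$ has empirical law within $\eps$ of $\varpi$ and $|\frac1N(V^u)^\top V^v-Q_{u\wedge v}|\le\eps$ for all $u,v$.

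Index the columns by $\alpha=(u,a)$ with $a\in\{1,2\}$. Put $w_{(u,1)}=k^{-\ell}$ and $w_{(u,2)}=\Lambda k^{-\ell}$, let $(W^{(u,1)},W^{(u,2)})=\mathbf W(Y^u)$, and define
\[
\mathcal H(V)=\tfrac12\sum_\alpha w_\alpha\ip{V^\alpha}{W^\alpha V^\alpha}.
\]
With probability at least $e^{-o(N)}$, the truncated version of $\sup_\Sigma\mathcal H$ is at least $e+\Lambda e_*-\eps$. This supremum depends on $O(N^2)$ independent variables, each with effect $O(N^{-3/2})$. By the bounded differences inequality and \eqref{eq:trunc},
\begin{equation}\label{eq:lower}
\E\sup_\Sigma\mathcal H\ge e+\Lambda e_*-K\eps-o(1).
\end{equation}

\emph{Step 2: Gaussian comparison.} An entry is never resampled between the leaves $u$ and $v$ with a probability $p_{u\wedge v}$. These satisfy $p_0\le\dots\le p_\ell=1$ and $p_0\le\exp(-2^Ja_N/N)\to0$. By Lindeberg's principle we may take the $W^\alpha$ to be GOE matrices with covariances $c_{(u,a),(v,b)}=p_{u\wedge v}C_{ab}$. These are nonnegative because $\beta_2\ge0$. We may also replace $\Sigma$ by a net with $\log|\Sigma|\le KN\log(1/\eps)$, at a cost $K\eps$.

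The matrices $T_j=p_jQ_j$ increase in $j$. Let $H$ be a Gaussian branching random walk on the tree, with values in $2\times2$ matrices, whose covariance at depth $j$ is $\E H_{ca}H_{db}=C_{cd}(T_j)_{ab}$. Take $N$ independent copies, one for each coordinate, and set
\[
\mathcal K(V)=\sum_{u,a}w_{(u,a)}\ip{V^{(u,a)}}{H^u_{aa}} .
\]
Write $Q_{\alpha\alpha'}=(Q_{u\wedge v})_{ab}$ for $\alpha=(u,a)$ and $\alpha'=(v,b)$. A direct computation gives
\[
N\E\big[\mathcal H(V)\mathcal H(\tilde V)-\mathcal K(V)\mathcal K(\tilde V)\big]=\tfrac12\sum_{\alpha,\alpha'}w_\alpha w_{\alpha'}c_{\alpha\alpha'}\big(\ip{V^\alpha}{\tilde V^{\alpha'}}-Q_{\alpha\alpha'}\big)^2-\text{const}.
\]
The sum is nonnegative, and it is at most $K\eps^2$ when $V=\tilde V\in\Sigma$. So the increments of $\mathcal H$ have variance at most that of the increments of $\mathcal K$ plus $K\eps^2/N$. Add independent $\mathcal N(0,K\eps^2/N)$ variables to the values of $\mathcal K$. The Sudakov--Fernique inequality yields
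\begin{equation}\label{eq:SF}
\E\max_\Sigma\mathcal H\le\E\max_\Sigma\mathcal K+K\eps\sqrt{\log(1/\eps)},
\end{equation}
with $K$ independent of $\eps$.

\emph{Step 3: one ray of the tree.} The maximum of $\mathcal K$ concentrates. Take a typical realization of the fields and a maximizer, and form the empirical law over $i$ of $(\theta_i,(V_i^u)_u,H_i)$. Let $N\to\infty$ and then $\eps\to0$ along subsequences on which $\ell$, $p_j$, $Q_j$ and these laws converge. We obtain random variables $(\Theta,(V^u)_u,H)$ such that
\[
(\Theta,V^u)\sim\varpi,\qquad \E V^u(V^v)^\top=Q_{u\wedge v},\qquad T_0=0,\qquad T_\ell=Q_\ell=Q,
\]
and $H$ is the branching random walk, independent of $\Theta$.

Choose a uniformly random ray. Let $H_j$ be the value of $H$ at its vertex of depth $j$, and let $V_j$ be the average of $V^u$ over the leaves below that vertex. Write $V_\ell=(X,\sm')$. Then $\E V_\ell V_j^\top=\E V_jV_j^\top\succeq Q_j$, and so
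\begin{equation}\label{eq:res}
\E(V_\ell-V_j)(V_\ell-V_j)^\top\preceq Q-Q_j\preceq Q-T_{j+1}+3\delta I .
\end{equation}
Given all the variables on the tree and the ray up to depth $j$, the increment $H_{j+1}-H_j$ is uniform among $k$ i.i.d.\ Gaussians. Let $k\to\infty$ along a subsequence. By the law of large numbers, in the limit this increment is independent of $(\Theta,V_0,H_0,\dots,V_j,H_j)$. By \eqref{eq:lower} and \eqref{eq:SF},
\[
e+\Lambda e_*\le\E[X(H_\ell)_{11}]+\Lambda\,\E[\sm'(H_\ell)_{22}].
\]
The variable $(H_\ell)_{22}$ is $\mathcal N(0,\beta_*q)$ and independent of $\Theta$. So Lemma~\ref{lem:rigid} gives
\begin{equation}\label{eq:split}
e\le\E[X(H_\ell)_{11}],\qquad \E[\sm'(H_\ell)_{22}]\ge e_*-(|e|+\sqrt{\beta_1}S)/\Lambda .
\end{equation}

\emph{Step 4: continuous time.} Interpolate the $T_j$ linearly to a path $T(r)$, parametrized by $r=\tr T(r)\in[0,\bar r]$, where $\bar r=\tr Q$. Interpolate the $H_j$ by independent Gaussian bridges. Put $V(r)=V_j$ for $\tr T_j\le r<\tr T_{j+1}$, and $V(\bar r)=(X,\sm')$. The paths $T$ are uniformly Lipschitz.

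Let $\delta\to0$ and $\Lambda\to\infty$, and take a weak limit, keeping $V$ only at rational times and at $\bar r$. In the limit, $T$ is a continuous increasing path from $0$ to $Q$, and $H$ is a continuous Gaussian process with covariance $C\otimes T(r\wedge r')$. Its increments after time $r$ are independent of
\[
\mathcal G_r=\sigma\big(\Theta,\ H(r'),\ V(r'):r'\le r\big).
\]
By \eqref{eq:res}, for rational $r$,
\begin{equation}\label{eq:res2}
\E\big(V(\bar r)-V(r)\big)\big(V(\bar r)-V(r)\big)^\top\preceq Q-T(r).
\end{equation}
Let $(\xi,\xi_*)=(H_{12}(\bar r),H_{22}(\bar r))$. This pair is $\mathcal N(0,qC)$ and independent of $\Theta$, and we define $U$, $Z$ and $\sm$ from it. By \eqref{eq:split}, $e\le\E[XH_{11}(\bar r)]$. By \eqref{eq:split} and the equality case of Lemma~\ref{lem:rigid}, $\sm'=\sm$.

\emph{Step 5: revealing the field of $m$.} Let $\tilde{\mathcal G}_r=\mathcal G_r\vee\sigma(\xi,\xi_*)$, and define
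\[
\tau(r)=\min_{a\in\R}\ (1,-a)\big(Q-T(r)\big)(1,-a)^\top .
\]
Let $a_r$ be the minimizer, taken to be $0$ if $T_{22}(r)=q$. The function $\tau$ is nonincreasing, with $\tau(0)=S-t_0$ and $\tau(\bar r)=0$. It is also continuous. Indeed, let $r_*$ be the first time that $T_{22}=q$. Before $r_*$, $\tau$ is a Schur complement with positive denominator. From $r_*$ on, it equals $S-T_{11}(r)$. For $r<r_*$ we have $\tau(r_*)\le\tau(r)\le S-T_{11}(r)$, which gives continuity at $r_*$.

Set
\[
D_r=\big(H_{11}(\bar r)-H_{11}(r)\big)-a_r\big(H_{12}(\bar r)-H_{12}(r)\big).
\]
This has variance $\beta_1\tau(r)$, and $H_{11}(\bar r)-D_r$ is $\tilde{\mathcal G}_r$-measurable. For $r'\ge r$, the choice of $a_{r'}$ makes $D_{r'}$ uncorrelated with $H_{c2}(\bar r)-H_{c2}(r)$ for both $c=1,2$. Hence $(D_{r'})_{r'\ge r}$ is independent of $\tilde{\mathcal G}_r$.

For $t\in[t_0,S]$ let $r(t)$ be the last time at which $\tau=S-t$, and put
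\[
\cF_t=\tilde{\mathcal G}_{r(t)},\qquad B_t=(D_0-D_{r(t)})/\sqrt{\beta_1}.
\]
Then $B$ has a modification that is an $(\cF_t)$-Brownian motion, and
\[
H_{11}(\bar r)=\frac Mq\xi+\sqrt{\beta_1}B_S .
\]

Since $\sm'=\sm$ is $\tilde{\mathcal G}_0$-measurable, the variable $V_1(r)+a_r(\sm'-V_2(r))$ is $\cF_t$-measurable for rational $r\le r(t)$. By \eqref{eq:res2} it predicts $X$ with mean square error at most $\tau(r)$. Letting $r\uparrow r(t)$ gives $S-\E X_t^2\le S-t$. So the control is admissible. Since $\xi=U-\beta_2q\Theta$,
\[
e\le\E\Big[X\Big(\frac MqU+\sqrt{\beta_1}B_S\Big)\Big]-\beta_2MM'\le\pa(S,M)+\frac{\beta_2}2M^2+\frac{\beta_3}4S^2-\beta_2MM' .
\]
This is \eqref{eq:goal}.
\end{proof}

\section{Removing the Excess Term}\label{app:orth}

We use \cite[Theorem 1.2(a)]{FJSW}. In our normalization it states that if the data are Gaussian and $\Psi'(q)<1$, then every matrix $P$ of polynomials in $Y$ of degree $o(N)$ satisfies
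\begin{equation}\label{eq:fjsw}
N^{-2}\E|\theta\theta^\top-P|^2\ge\rho^2-q^2-o(1).
\end{equation}
The error is uniform for a given degree sequence, so the coefficients may depend on an independent seed.

\begin{lem}\label{lem:poly}
For Gaussian data, if $t_N\to\infty$ slowly enough, there is a matrix $P$ of polynomials of degree at most $\sqrt N$, with independent random coefficients, such that $N^{-1}|mm^\top-P|\to0$ in $L^{10}$.
\end{lem}

\begin{proof}
Call a sequence of random variables \emph{approximable} if it has bounded moments and, for all $p$ and $\eps$, is eventually within $\eps$ in $L^p$ of a polynomial of degree $O(\log N)$. For a variable with superscript $I$, we require that the polynomial avoid the rows in $I$. This class is closed under three operations.
\begin{itemize}
\item Sums, products, and averages of exchangeable families.
\item The sums $\sum_jA^*_{ij}y_j^{I\cup i}$, since their $L^p$ norm is at most $K_p\max_j\|y_j^{I\cup i}\|_{L^p}$.
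\item The map $\zeta\mapsto\varphi(\zeta)$, when the tuple $\zeta$ converges in law to a limit with an exponential moment, $\varphi$ is almost surely continuous at this limit, and $\varphi(\zeta)$ has bounded moments. This holds because polynomials are dense in $L^p$ of the limit law.
\end{itemize}
Outside the spectral case, Proposition~\ref{prop:se} and induction show that every Bayes iterate $f_i^{t,I}$ is approximable.

In the spectral case, let $\omega'$ be an independent standard Gaussian vector. Let $w^I$ be $\sqrt N$ times its projection on $v^I$, and let $\varsigma^I=\operatorname{sgn}(v^I\cdot\omega')$. Take $n=\lceil K\log N\rceil$ with $K$ large. By the spectral facts in Lemma~\ref{lem:init}, the coordinates of $w^I-\sqrt N(A^{*I}/\lambda_*)^n\omega'$ tend to zero in every $L^p$. The exceptional event is negligible because $\E\|A^*\|_{\rm op}^{pn}\le N^{K_p}$. Hence $\varsigma^Iv_i^I=\sqrt{q_0}\,w_i^I/\|w^I\|$ is approximable.

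If $\pQ$ is not symmetric, we remove the sign by multiplying with $\frac1N\sum_j\sin(a\varsigma^Iv_j^I)/\E\sin(a\mathsf f^0)$, and proceed as before. If $\pQ$ is symmetric, then $\eta_r$ is odd and $\pP(\varsigma^I\ne\varsigma^{I\cup i})\to0$, so the induction applies to $\varsigma^If_i^{t,I}$. In all cases $f_i^{t,\emptyset}f_j^{t,\emptyset}$ is approximable for each $t$, and a diagonal argument concludes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:threshold}]
Use the norm $(N^{-2}\E|\cdot|^2)^{1/2}$ on random matrices. In case (a), clip $x$, and let $\mathcal P$ be the space of matrices that are functions of $Y$ and the seeds. In case (b), let $\mathcal P$ consist of those of degree at most $2D+\sqrt N$.

The matrix $mm^\top$ is within $o(1)$ of $\mathcal P$, by the discussion of signs in Appendix~\ref{app:mp} or by Lemma~\ref{lem:poly}. The residual $\mathcal E=\theta\theta^\top-mm^\top$ has squared norm $\rho^2-q^2+o(1)$. By Bayes optimality or by \eqref{eq:fjsw}, this is asymptotically minimal over $\mathcal P$. Hence the projection of $\mathcal E$ on $\mathcal P$ tends to zero.

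Let $F=xx^\top\big(I-\frac2{qN}mm^\top\big)$, or $F=xx^\top$ if $q=0$, in which case $m=0$. This matrix has bounded norm and is within $o(1)$ of $\mathcal P$. In case (b) we use H\"older's inequality with $\frac25+\frac1{10}=\frac12$. Since $\|m\|^2$ and $\ip m\theta$ tend to $q$,
\[
o(1)=N^{-2}\E\tr(F^\top\mathcal E)=\E\big(\ip x\theta-\ip xm\big)^2+o(1).
\]
So $\ip{\hat x}{\theta-m}\to0$ on the event that $x$ is feasible. Now apply Theorem~\ref{th:stable} with $\eps/2$.
\end{proof}

\section{The Parisi Form and the Examples}\label{app:rest}

\begin{proof}[Proof of Proposition~\ref{prop:dual}]
We use the control representation of \cite{AC}, which follows from It\^o's formula in any filtration:
\[
\Phi_{\gamma,\mu}(t_0,y)=\sup_{u\text{ adapted}}\E\Big[\Phi_{\gamma,\mu}\Big(S,y+\beta_1\int_{t_0}^S\gamma u\,dt+\sqrt{\beta_1}B_S\Big)-\frac{\beta_1}2\int_{t_0}^S\gamma u^2dt\Big].
\]
Write the terminal condition as a maximum over $X$. For given $X$ the best choice is $u_t=X_t$. So the expression in braces in the proposition is the supremum, over all controls, of
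\[
\E\Big[X\Big(\frac MqU+\sqrt{\beta_1}B_S\Big)\Big]+\lambda(\E X\sm-M)+\mu(\E X^2-S)+\frac{\beta_1}2\int_{t_0}^S\gamma(t)(\E X_t^2-t)\,dt .
\]
This is an affine function of three expectations and of the nondecreasing function $t\mapsto\E X_t^2$. The set of these data in $\R^3\times L^1$ is convex, because controls can be mixed by a coin tossed at time $t_0$.

The set is also compact. Given a sequence of controls, take a weak limit of $(U,Z,B,X,(X_t)_{t\text{ rational}})$, and use the filtration generated by $(U,Z)$, $B$ and $(X_t)$. The Brownian and martingale properties pass to the limit. The monotone functions converge at rational times, and hence in $L^1$.

The minimax theorem now lets us exchange the infimum and the supremum, and the inner infimum enforces \eqref{eq:adm}. The constraint for almost every $t$ extends to all $t>t_0$ by monotonicity, and at $t_0$ it follows from Cauchy--Schwarz. Finally, an infimum of continuous functions on a closed set is upper semicontinuous.
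\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sep}]
Let $\pQ$ be Bernoulli$(\rho)$ with $\rho$ small, and let $\lambda=\rho^{-3/4}$. Take $g=-\frac12(y-\lambda w)^2$ and $Y=\lambda\theta\theta^\top/\sqrt N+\text{noise}$. In the first task the noise is standard Gaussian. In the second it is the equal mixture of $\mathcal N(\pm\sqrt{1-\sigma^2},\sigma^2)$. Both tasks satisfy Assumption~\ref{ass} with $\beta_1=\beta_2=\beta_3=\lambda^2$.

We have $\cL_N(\theta)\to\lambda^2\rho^2/4=\sqrt\rho/4$. By Lindeberg's principle and a union bound, $\frac12\ip x{Wx}\le K\lambda S_N(x)^{4/3}+o(1)$ on $\{0,1\}^N$, with an absolute constant $K$. Also $M_N\le\min(S_N,\rho)+o(1)$, and $K\lambda S^{4/3}\le c\lambda^2S^2+K_c/\lambda$ for every $c>0$. Hence $\OPT\sim\sqrt\rho/4$ as $\rho\to0$.

In the first task $\beta_*=\lambda^2$. Bounding the posterior probability by the posterior odds gives $\Psi(r)\le\rho^2e^{\lambda^2r}/(1-\rho)$. So $q\le2\rho^2$, and $\Psi'(q)=\lambda^2\E\sm^2(1-\sm)^2\le2\sqrt\rho<1$.

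In \eqref{eq:control} we may take $\Theta$ conditionally independent of the control given $(U,Z)$. Then $\E X\Theta=M$, and $\frac MqU+\lambda B_S$ is $\lambda^2M\Theta$ plus a centred Gaussian of variance $\lambda^2S$. Since $X$ is the indicator of an event of probability $S$, and $M^2\le qS$,
\[
\pa(S,M)\le\lambda S^{3/2}\sqrt{2\log(1/S)}+\frac{\lambda^2}2qS-\frac{\lambda^2}4S^2\le\frac K\lambda+\frac{\lambda^2q^2}2=O(\rho^{3/4}).
\]
So $\ALG/\OPT\to0$ as $\rho\to0$, and Theorem~\ref{th:threshold}(b) applies.

In the second task, let $\sigma\to0$ with $\rho$ fixed. Then $\beta_*\to\infty$ and $q\to\rho$. Let $X$ be a sample from the law of $\Theta$ given $Z$, drawn at time $t_0$. This control is admissible for $(S,M)=(\rho,q)$. Its value is $\lambda^2(q\rho-q^2/2-\rho^2/4)$, which tends to $\sqrt\rho/4$. Now apply Theorem~\ref{th:alg}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:binary}]
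Theorem~\ref{th:alg} gives $\ALG\le\OPT$. For the converse, rescale $g$ so that $\beta_1=1$. Then $\beta_2^2\le\beta_*$ by Cauchy--Schwarz.

\emph{Step 1: $\Psi(r)<r$ for all $r>q$.} This is clear if $\pQ$ is a point mass. Otherwise, let $\mathsf v$ be the posterior variance in the scalar channel defining $\Psi(r)$. It lies in $(0,1)$ almost surely, and $\E\mathsf v=1-\Psi(r)$. The linear estimator gives $1-\Psi(r)\le1/(1+\beta_*r)$. Using the standard identity $\Psi'(r)=\beta_*\E\mathsf v^2$, we get
\[
r\Psi'(r)<\beta_*r(1-\Psi(r))\le\Psi(r).
\]
So $\Psi(r)/r$ is strictly decreasing. This proves the claim if $q>0$. If $q=0$, use also that $\Psi'(0)=\beta_*\le1$.

\emph{Step 2: the Parisi martingale.} Fix $b>1$. Let $bF_b(h)$ be the limiting free energy of the Sherrington--Kirkpatrick model with Gibbs weights $\exp\big(bN(\frac12\ip x{Wx}+h\ip x{\mathbf 1})\big)$. Use Lindeberg's principle, the change of variables $x_i\mapsto\theta_ix_i$, and the identity $u^2/2=\max_M(Mu-M^2/2)$. These give
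\[
\OPT+\beta_3/4\le\max_{M\in\R}\big[F_b(\beta_2M)-\beta_2M^2/2\big].
\]
Let $M\ge0$ be a maximizer, with $M=0$ if $\beta_2=0$, and put $h=\beta_2M$.

The Parisi formula \cite{Tal} states that $F_b(h)$ is the minimum of $\Phi(0,h)-\frac12\int_0^1t\gamma(t)\,dt$ over $\gamma(t)=b\,\nu[0,t]$, where $\nu$ is a probability measure on $[0,1]$. Here $\Phi$ solves the equation of Section~\ref{sec:formula} with $\Phi(1,y)=b^{-1}\log2\cosh by$. For the minimizer, let
\[
dy_t=\gamma(t)\chi_t\,dt+dB_t,\qquad y_0=h,\qquad \chi_t=\partial_y\Phi(t,y_t).
\]
We use the following facts.
\begin{itemize}
\item The support of $\nu$ is an interval $[q_-,q_+]$ with $0<q_+<1$, and $q_->0$ if $h>0$. This is \cite[Theorem 1.1]{L2} for $h>0$ and the main theorem of \cite{L1} for $h=0$.
\item The process $\chi$ is a martingale with $\frac d{dt}\E\chi_t^2=\E[\partial_y^2\Phi(t,y_t)^2]$. At positive points of the support, $\E\chi_t^2=t$ and this derivative is at most one \cite[Section 2]{L2}.
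\end{itemize}
On $[0,q_-]$ the process $\partial_y^2\Phi(t,y_t)$ is a martingale, so the derivative is at most one there too. Hence $\E\chi_t^2\ge t$ on $[0,q_+]$.

The convex function $u\mapsto F_b(\beta_2u)$ is touched from above at $M$, up to additive constants, by both $\beta_2u^2/2$ and $\Phi(0,\beta_2u)$. Comparing derivatives gives $\chi_0=M$. If $\beta_2=0$, both sides are zero.

Let $J=\int_0^{q_+}t\gamma(t)\,dt$. It\^o's formula and the martingale property give
\[
\Phi(0,h)=\E\Phi(q_+,y_{q_+})-J/2,\qquad \E[\chi_{q_+}y_{q_+}]=\E[\chi_{q_+}(h+B_{q_+})]+J .
\]
Moreover $\Phi(q_+,y)=b^{-1}\log2\cosh by+\frac b2(1-q_+)$, so $b(1-q_+)=\E\partial_y^2\Phi(q_+,y_{q_+})\le1$. Using $\log\cosh z\le z\tanh z$, we obtain
\begin{equation}\label{eq:Fb}
F_b(h)\le\E[\chi_{q_+}(h+B_{q_+})]+\frac{\log2}b+\frac b4(1-q_+)^2\le\E[\chi_{q_+}(h+B_{q_+})]+\frac1b .
\end{equation}

\emph{Step 3: the martingale does not need $\Theta$.} Start the diffusion from $h\Theta$ instead of $h$, with $\Theta$ independent of $B$. Since $\Phi$ is even, $\E\chi_t^2$ is unchanged, $\E\Theta\chi_t=M$, and \eqref{eq:Fb} holds with $h\Theta$ in place of $h$ on the right.

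Suppose $M>0$, and put $r=M^2/q_-$. The variable $\chi_{q_-}$ is a function of $h\Theta+B_{q_-}$, whose signal-to-noise ratio is $\beta_2^2r\le\beta_*r$. Cauchy--Schwarz gives $M^2\le q_-\Psi(r)$, that is, $r\le\Psi(r)$. By Step 1, $r\le q$, and so $t_0=M^2/q\le q_-$.

Thus the diffusion has no drift before $t_0$, and $(\Theta,y_{t_0})$ has the law of $(\Theta,\frac MqU)$. We may therefore start it at time $t_0$ from $\frac MqU$. The same is trivially true if $M=0$.

Let $X\in\{-1,1\}$ be drawn at time $q_+$ with conditional mean $\chi_{q_+}$. By \eqref{eq:suff}, $\E X\sm=\E X\Theta=M$, so this control is admissible for $(1,M)$. By \eqref{eq:Fb},
\[
\ALG\ge\pa(1,M)\ge F_b(h)-\frac1b-\frac{\beta_2}2M^2-\frac{\beta_3}4\ge\OPT-\frac1b .
\]
Let $b\to\infty$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AC} A. Auffinger and W.-K. Chen, The Parisi formula has a unique minimizer, \emph{Comm. Math. Phys.} 335 (2015).
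\bibitem{BLM} M. Bayati, M. Lelarge and A. Montanari, Universality in polytope phase transitions and message passing algorithms, \emph{Ann. Appl. Probab.} 25 (2015).
\bibitem{BN} F. Benaych-Georges and R. R. Nadakuditi, The eigenvalues and eigenvectors of finite, low rank perturbations of large random matrices, \emph{Adv. Math.} 227 (2011).
\bibitem{CH} P. Carmona and Y. Hu, Universality in Sherrington--Kirkpatrick's spin glass model, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 42 (2006).
\bibitem{EMS} A. El Alaoui, A. Montanari and M. Sellke, Optimization of mean-field spin glasses, \emph{Ann. Probab.} 49 (2021).
\bibitem{FJSW} D. Fu, C. Jones, Y. Sohn and A. S. Wein, Degree-$o(n)$ optimality of approximate message passing, arXiv:2611.35830.
\bibitem{GJS} D. Gamarnik, A. Jagannath and S. Sen, The overlap gap property in principal submatrix recovery, \emph{Probab. Theory Related Fields} 181 (2021).
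\bibitem{GJW} D. Gamarnik, A. Jagannath and A. S. Wein, Hardness of random optimization problems for Boolean circuits, low-degree polynomials, and Langevin dynamics, \emph{SIAM J. Comput.} 53 (2024).
\bibitem{GJK} C. Grant, A. Jagannath and J. Ko, Pseudo-maximum likelihood theory for high-dimensional rank one inference, arXiv:2503.01708.
\bibitem{HS} B. Huang and M. Sellke, Tight Lipschitz hardness for optimizing mean field spin glasses, \emph{Comm. Pure Appl. Math.} 78 (2025).
\bibitem{HS2} B. Huang and M. Sellke, Strong low degree hardness for stable local optima in spin glasses, arXiv:2501.06427.
\bibitem{HSS} B. Huang, M. Sellke and N. Sun, Algorithmic threshold for high-dimensional projection pursuit I: general theory, arXiv:2608.29416.
\bibitem{KY} A. Knowles and J. Yin, The isotropic semicircle law and deformation of Wigner matrices, \emph{Comm. Pure Appl. Math.} 66 (2013).
\bibitem{LM} M. Lelarge and L. Miolane, Fundamental limits of symmetric low-rank matrix estimation, \emph{Probab. Theory Related Fields} 173 (2019).
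\bibitem{Li} Z. Li, Almost sharp equivalence between approximate message passing and low-degree polynomials, arXiv:2609.06988.
\bibitem{L1} P. Lopatto, Full replica symmetry breaking in the Sherrington--Kirkpatrick model, arXiv:2607.11756.
\bibitem{L2} P. Lopatto, Parisi measure of the Sherrington--Kirkpatrick model with external field, arXiv:2610.00127.
\bibitem{Mon19} A. Montanari, Optimization of the Sherrington--Kirkpatrick Hamiltonian, \emph{FOCS} (2019).
\bibitem{Mon26} A. Montanari, Spin glass concepts in computer science, statistics, and learning, arXiv:2602.23326.
\bibitem{MV} A. Montanari and R. Venkataramanan, Estimation of low-rank matrices via approximate message passing, \emph{Ann. Statist.} 49 (2021).
\bibitem{MW} A. Montanari and A. S. Wein, Equivalence of approximate message passing and low-degree polynomials in rank-one matrix estimation, \emph{Probab. Theory Related Fields} 191 (2025).
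\bibitem{MZ} A. Montanari and K. Zhou, Replica symmetry breaking and algorithmic thresholds in empirical risk minimization under multi-index model, arXiv:2606.28573.
\bibitem{Mou} J.-C. Mourrat, Un-inverting the Parisi formula, arXiv:2308.10715.
\bibitem{Sel} M. Sellke, Optimizing mean field spin glasses with external field, \emph{Electron. J. Probab.} 29 (2024).
\bibitem{Sub} E. Subag, Following the ground states of full-RSB spherical spin glasses, \emph{Comm. Pure Appl. Math.} 74 (2021).
\bibitem{Tal} M. Talagrand, The Parisi formula, \emph{Ann. of Math.} 163 (2006).
\end{thebibliography}

\end{document}
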